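# Representations over the rationals as a categorical centre

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over an algebraic closure $\mathbf k$ of $\mathbf F_p$, and let $F$ be the Frobenius map of an $\mathbf F_q$-structure. Suppose first that $G$ is adjoint. Let $\epsilon$ be the automorphism of the Weyl group induced by $F$, and let $\mathbf c$ be an $\epsilon$-stable two-sided cell. Lusztig's theorem [L4, 6.3, 7.1] identifies the unipotent $\bar{\mathbf Q}_l$-representations of $G^F$ belonging to $\mathbf c$ with the $\epsilon$-centre of a monoidal category $C_{\mathbf c}$ of Soergel bimodules.

Both sides make sense over $\mathbf Q$. This paper finds the form which the theorem takes over $\mathbf Q$, hence over every field of characteristic $0$.

Two changes are needed. First, $\epsilon$ must be replaced by the automorphism $\psi$ induced by $F$ itself; the two become isomorphic over $\mathbf Q(\sqrt q)$. Second, the $\psi$-centre has an even part $\mathcal Z^0_{\mathbf Q}$ and an odd part $\mathcal Z^1_{\mathbf Q}$. The odd part must be twisted by the quaternion algebra $\mathbb H_p$ ramified exactly at $p$ and $\infty$. We obtain
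$$\operatorname{Rep}^{\mathbf c}_{\mathbf Q}(G^F)\simeq \mathcal Z^0_{\mathbf Q}\oplus(\mathbb H_p\otimes\mathcal Z^1_{\mathbf Q}).\tag{a}$$

**0.2.** The main result, Theorem 6.3, proves the analogue of 0.1(a) for all representations of $G^F$. It also covers groups with connected centre, where an explicit cocycle appears, and 7.1 passes to arbitrary $G$. We obtain two further statements.

(a) *For adjoint $G$, the Jordan decomposition of characters preserves Brauer classes, when the Galois group acts on the endoscopic groups by diagram automorphisms* (5.2, 6.2).

(b) *For any connected reductive $G$, every irreducible character of $G^F$ has Schur index at most $2$ over $\mathbf Q$* (7.2).

There is no restriction on $p$ or $q$. As in [L4], the Suzuki and Ree groups are excluded. The centre is related to $G^F$-equivariant motives by a natural functor. The passage from motives to representations uses the Hasse principle, so the equivalence 0.1(a) is specified only up to isomorphism.

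**0.3.** Over $\bar{\mathbf Q}_l$, Lusztig's theorem was extended to all representations in [L5] and related to endoscopic groups in [LY]. Versions using the categorical trace of Frobenius are due to Eteve, Zhu, Gaitsgory–Rozenblyum–Varshavsky and Reeves; see [E1], [E2], [GRV], [R]. Their comparisons with $G^F$ use $l$-adic or mod $l$ coefficients, with $l\ne p$. Such coefficients do not see the places $p$ and $\infty$, where the twist in 0.1(a) lives.

The Schur indices of unipotent characters were studied by Ohmori, Lusztig and Geck [O1], [L3], [G1], [G2]. Statement 0.2(b) was known for special families, such as $SL_n$ [T]; to my knowledge it is new in general. Galois equivariance of the Jordan bijection is proved in [SV].

Several ideas below are borrowed. The Hasse principle is used for Schur indices in [L3], and crystalline cohomology in [O2]. Tate motives on flag varieties come from [SW], and the base change argument in 3.3 from [BN].

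**0.4.** *Notation.* Until Section 7, $G$ has connected centre. Fix an $F$-stable Borel subgroup $B=TU$ with $T$ an $F$-stable maximal torus. Let $W$ be the Weyl group, $|\cdot|$ its length function, $\Phi\supset\Phi^+$ the roots, and $\nu=|\Phi^+|$. Fix $n$ prime to $p$ and divisible by every $|T^{wF}|$. Let $T_n$ be the $n$-torsion of $T$.

Let $\Lambda$ be a finite Galois extension of $\mathbf Q$ with group $\Gamma$. We take it large enough to contain the $np$-th roots of $1$ and to split the finitely many semisimple algebras which occur. Fix $l\neq p$ and $\Lambda\subset\bar{\mathbf Q}_l$. Set
$$\Xi=\operatorname{Hom}(T_n,\Lambda^*),\qquad A=\operatorname{Hom}((G/G_{der})^F,\Lambda^*),\qquad \mathcal G=A\rtimes\Gamma .$$
The group $\mathcal G$ acts on $\operatorname{Rep}_\Lambda(G^F)$ by tensor product and Galois conjugation. The Lang isogeny attaches to $\lambda\in A$ a multiplicative local system $\mathcal L_\lambda$ on $G$. Its restriction to $T$ gives an element of $\Xi$, so $\mathcal G$ also acts on $\Xi$.

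## Contents

1. Brauer classes.
2. Motives on pairs of flags.
3. The trace of Frobenius.
4. Unipotent representations.
5. Jordan decomposition.
6. Equivalence with the $\psi$-centre over $\mathbf Q$.
7. Schur indices.

## 1. Brauer classes

**1.1.** Let $E$ be a finite group mapping to $\Gamma$ and acting semilinearly on a $\Lambda$-linear category. Let $X$ be an object fixed by $E$ up to isomorphism, with $\operatorname{End}X=\Lambda$. The pairs $(g,\ gX\xrightarrow{\sim}X)$ form an extension of $E$ by $\Lambda^*$. We denote its class by $[X]\in H^2(E,\Lambda^*)$, and omit restriction and inflation from the notation. These classes add under tensor products. Taking determinants gives:

(a) *If the extension acts semilinearly on a space of dimension $m$, with $\Lambda^*$ acting by scalars, then $m[X]=0$.*

If $E=\operatorname{Gal}(\Lambda/K)$, then $[X]\in\operatorname{Br}K$. For an irreducible representation with character field $K$, the order of this class is the Schur index.

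Let $g\in E$ be an involution acting as complex conjugation for some embedding $\Lambda\subset\mathbf C$. Restriction to $g$ gives a sign $\operatorname{sgn}_g[X]\in\operatorname{Br}\mathbf R=\{\pm1\}$. Suppose that $X=\rho$ is a representation of a finite group, and that $g$ acts by conjugation followed by a linear character twist or by an involutive automorphism. Combining $g\rho\cong\rho$ with an invariant Hermitian form gives the Frobenius–Schur rule:

(b) *The corresponding twisted invariant bilinear form on $\rho$ is $\operatorname{sgn}_g[\rho]$-symmetric.*

**Lemma 1.2.** *Let $M$ be a Chow motive over $\mathbf k$ with coefficients in $\Lambda$. Assume that $\operatorname{End}M=\Lambda$, that $M$ has Euler characteristic $\pm1$, and that $M$ is fixed by $\operatorname{Gal}(\Lambda/K)$. Let $\pi\in K$ be its Frobenius endomorphism over a sufficiently large field $\mathbf F_Q$. For a finite place $v$ of $K$,*
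$$\operatorname{inv}_v[M]=0\quad(v\nmid p),\qquad \operatorname{inv}_v[M]=\pm[K_v:\mathbf Q_p]\,v(\pi)/v(Q)\quad(v\mid p).$$
*The sign depends only on conventions.*

This is Tate's argument for abelian varieties; compare [M]. Let $m=[\Lambda:K]$. The endomorphism algebra of $M$ as a motive with coefficients in $K$ is the crossed product $\mathcal A$ of degree $m$ attached to $[M]$. For $v\nmid p$, the $v$-adic cohomology is a virtual $\mathcal A_v$-module of dimension $\pm m$. Hence $\mathcal A_v$ is split.

For $v\mid p$, the $v$-part of crystalline cohomology consists of isocrystals with $K_v$-action, all of slope $v(\pi)/v(Q)$. By Dieudonné–Manin these are multiples of one simple object. Its endomorphisms form a division algebra $\mathcal A'$ over $K_v$ with the stated invariant. Its rank over the completed maximal unramified extension of $K_v$ is the degree $m'$ of $\mathcal A'$. Homomorphisms from it to the cohomology form a virtual $\mathcal A_v\otimes\mathcal A'^{\,op}$-module of dimension $\pm mm'$. So this algebra is split. $\square$

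## 2. Motives on pairs of flags

**2.1.** For a quotient stack $Z$ over $\mathbf k$, let $\mathcal D(Z)$ be the category of constructible Beilinson motives with coefficients in $\Lambda$. See [CD1], and [Kh, Appendix A], [RS] for stacks. Write $\langle i\rangle=(i)[2i]$. We use the following standard facts.

- The six operations and base change are available. For smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$. Universal homeomorphisms induce equivalences.
- There is an $l$-adic realization $r$ commuting with the six operations [CD2]. We trivialize the $l$-adic Tate twist.
- On $\operatorname{Spec}\mathbf k$ we have $\operatorname{Hom}(\Lambda,\Lambda(i)[j])=0$ unless $i=j=0$, by Quillen's computation of $K$-groups.
- Smooth inverse images, proper direct images and external products preserve weight $0$. Over $\mathbf k$, the objects of weight $0$ are the Chow motives [H].

Weights on stacks are tested on smooth charts. Direct image along a gerbe with finite abelian band is the projection to the trivial character of the band. We write $\int$ for proper direct image.

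**2.2.** Let $\tilde B$ be the pullback of $B\to T$ along the $n$-th power map of $T$. Set $\tilde{\mathcal B}=[G/\tilde B]$ and $\mathcal Y=[G\backslash\tilde{\mathcal B}^2]$. The category $\mathcal D(\mathcal Y)$ is monoidal for
$$(XY)(b,b'')=\int_{b'}X(b,b')\otimes Y(b',b'').$$
It has the monoidal automorphism $\psi=F^*$. It has a commuting action of $\mathcal G$, in which $\lambda\in A$ acts by $\mathcal L_\lambda\otimes-$.

Verdier duality $\mathfrak DX=\mathcal Hom(X,\Lambda\langle\nu\rangle)$ is monoidal: two pairings are convolved by multiplying them and integrating over $b'$. We make $\mathfrak D$ commute with $\psi$ by sending a pairing $\beta$ to $q^{-\nu}F^*\beta$. This respects convolution because $F$ has degree $q^\nu$ on $\tilde{\mathcal B}$.

The Bruhat stratum $\mathcal Y_w$ is the classifying stack of an extension of $T\times T_n$ by a connected unipotent group. Each $\chi\in\Xi$ defines on it a rank one Artin motive with right monodromy $\chi$ and left monodromy $w\chi$. Let $\Delta_{w,\chi}$ and $\nabla_{w,\chi}$ be its $!$- and $*$-extensions.

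Let $s$ be a simple reflection with coroot $\check\alpha$. The rank one computations of [LY, §3] give:

(a) $\Delta_{w,s\chi}\Delta_{s,\chi}=\Delta_{ws,\chi}$ if $ws>w$.

(b) If $\chi\circ\check\alpha=1$, the Artin motive on $\mathcal Y_s$ extends to a rank one motive $L_{s,\chi}$ on the closure. There is a triangle $\Delta_{s,\chi}\to L_{s,\chi}\to\Delta_{1,\chi}$, and $\Delta_{s,\chi}L_{s,\chi}=L_{s,\chi}\langle-1\rangle$.

(c) Otherwise $L_{s,\chi}:=\Delta_{s,\chi}=\nabla_{s,\chi}$, and $L_{s,s\chi}L_{s,\chi}=\Delta_{1,\chi}\langle-1\rangle$.

Besides localization and homotopy invariance, these use only that a nontrivial Kummer sheaf on $\mathbf G_m$ is clean and has no cohomology. The same holds for motives, since $\mu_n$ acts trivially on the motive of $\mathbf G_m$ and on the stalk and costalk of $\Lambda_{\mathbf A^1}$ at $0$.

Let $\mathcal S$ be generated by the $\Delta_{1,\chi}$ and $L_{s,\chi}$ under products, sums, summands and $\langle\pm1\rangle$. Its objects have weight $0$, and it is stable under $\psi$, $\mathcal G$ and $\mathfrak D$. Let $\mathcal H$ be the thick subcategory it generates. Write $\operatorname{Hom}^\bullet(X,Y)=\bigoplus_i\operatorname{Hom}(X,Y\langle i\rangle)$.

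**Lemma 2.3.** (a) *For $X,Y\in\mathcal H$, realization gives an isomorphism*
$$\bigoplus_i\operatorname{Hom}(X,Y(i))\otimes\bar{\mathbf Q}_l\cong\operatorname{Hom}(rX,rY).$$

(b) *For $X,Y\in\mathcal S$ and $j\ne0$ we have $\operatorname{Hom}(X,Y[j])=0$.*

By 2.2(a)–(c) and induction, each object of $\mathcal S$ is a summand of an iterated extension of objects $\Delta_{w,\chi}\langle i\rangle$. By duality the same holds with $\nabla$. So we may take $X=\Delta_{w,\chi}$ and $Y=\nabla_{w',\chi'}\langle i\rangle$. All groups then vanish unless $(w,\chi)=(w',\chi')$. In that case they are the motivic and $l$-adic cohomology of $[\mathrm{pt}/T]$, and both are polynomial rings on Chern classes. $\square$

**2.4.** Let $R=\operatorname{End}^\bullet(\Delta_{1,\chi})=\operatorname{Sym}(X^*(T)\otimes\Lambda)$, with generators in degree $2$. Set $\Phi_\chi=\{\alpha\in\Phi;\ \chi\circ\check\alpha=1\}$, with positive roots $\Phi_\chi\cap\Phi^+$. Since the centre is connected, its Weyl group $W_\chi$ is the stabilizer of $\chi$ [DL, 5.13].

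Let $\mathcal S_{\chi\chi'}\subset\mathcal S$ be the part with monodromies $\chi,\chi'$. Lusztig and Yun [LY, §§7–9] identify the semisimple $l$-adic complexes with monodromies $\chi,\chi$ with the Soergel $R$-bimodules of $W_\chi$. Their equivalence is monoidal and is the identity on $R$. We refine it as follows. Functors and their isomorphisms are understood to be monoidal and to commute with $\langle1\rangle$.

(a) *There is an equivalence from $\mathcal S_{\chi\chi}$ to the evenly graded Soergel $R$-bimodules of $W_\chi$ which is the identity on $R$. It is unique up to a unique isomorphism.*

Among bimodules, $\Theta=R\otimes_{R^{W_\chi}}R$ represents the forgetful functor. Up to shift, it is the only indecomposable object of the smallest nonzero tensor ideal of objects. The shift is fixed by requiring $\operatorname{Hom}^\bullet(\Theta,1)$ to begin in degree $0$. A nonzero map $\Theta\to1$ removes all automorphisms, and exactly one map $\Theta\to\Theta\Theta$ is compatible with it.

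By 2.3 and [LY], the same description defines $\Theta\in\mathcal S_{\chi\chi}$ and a lax monoidal functor $\operatorname{Hom}^\bullet(\Theta,-)$ to graded bimodules. It is an equivalence onto the required category after extension of scalars, hence already over $\Lambda$. Any equivalence as in (a) preserves this description, so is isomorphic to this functor. Finally, an automorphism acts on each generator $R\otimes_{R^t}R$ by a nonzero scalar $c$. The generator is a summand of its own square, so $c^2=c$. This proves (a).

**2.5.** Let $\mathfrak o\subset\Xi$ be an $F$-stable $W$-orbit. For $\chi,\chi'\in\mathfrak o$, a unique $w\in W$ carries $\chi'$ to $\chi$ and $\Phi_{\chi'}^+$ to $\Phi_\chi^+$. These elements identify all the $\Phi_\chi$ with one based root system $\Phi_{\mathfrak o}$.

Let $H=H_{\mathfrak o}$ be the pinned adjoint group with this root system. The map $F$ acts on $\Phi_{\mathfrak o}$ by $q$ times a diagram automorphism, which defines a Frobenius map $F$ on $H$. Since $\Phi_{g\chi}=\Phi_\chi$, each $g\in\mathcal G$ gives a pinned isomorphism $H_{\mathfrak o}\to H_{g\mathfrak o}$ commuting with $F$. So does the map $\chi\mapsto\chi^{-1}$.

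Let $\mathcal S_H$ be the category of 2.2 for $H$, taken with $n=1$. Let $\mathcal S_{\mathfrak o}=\bigoplus_{\chi,\chi'\in\mathfrak o}\mathcal S_{\chi\chi'}$. Write $R=R_\chi\otimes R'_\chi$, where $R_\chi$ is generated by $\Phi_\chi$ and $R'_\chi$ by the $W_\chi$-invariant linear forms.

Each $\mathcal S_{\chi\chi'}$ contains an invertible object, namely a product of objects as in 2.2(c). It is unique up to shift by 2.4(a), and conjugation by it acts on $R$ by the element $w$ above. Let $\mathcal N_{\mathfrak o}$ be the additive monoidal subcategory generated by these objects, with morphisms generated by isomorphisms and the $R'_\chi$.

(a) *There is a monoidal equivalence $\mathcal S_H\boxtimes\mathcal N_{\mathfrak o}\simeq\mathcal S_{\mathfrak o}$. Under it $\psi$, the elements of $\mathcal G$, $\mathfrak D$, and the isomorphisms relating them are all products. On the first factor they are given by $F^*$, conjugation of scalars and Verdier duality, combined with the pinned isomorphisms above.*

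Indeed, 2.4(a) gives functors $i_\chi:\mathcal S_H\to\mathcal S_{\chi\chi}$ with $\mathcal S_H\otimes R'_\chi\simeq\mathcal S_{\chi\chi}$. For invertible $m\in\mathcal S_{\chi\chi'}$, uniqueness gives isomorphisms $i_\chi(X)m\cong m\,i_{\chi'}(X)$. These make $X\boxtimes m\mapsto i_\chi(X)m$ a monoidal equivalence.

The functors $\psi$, $g$, $\mathfrak D$ preserve invertible objects. They act on $R$ by $F^*$, by conjugation of scalars, and by the identity. Uniqueness therefore identifies them on the first factor. Each remaining compatibility is an equality of two isomorphisms between functors isomorphic to some $i_\chi$. It holds because $i_\chi$ has no nontrivial automorphism.

## 3. The trace of Frobenius

**3.1.** For $X\in\mathcal D(\mathcal Y)$ set
$$\operatorname{ch}X=\int_bX(b,Fb)\in\mathcal D([\mathrm{pt}/G^F]).$$
The inverse image here is along a smooth map of stacks. So $\operatorname{ch}X$ is a $G^F$-equivariant Chow motive when $X\in\mathcal S$. Write $\mathrm H^*(X)$ for its $l$-adic cohomology. The Euler characteristic of $\mathrm H^*(\Delta_{w,\chi})$ is $0$ or a Deligne–Lusztig character $R_w^\theta$, and every $R_w^\theta$ arises.

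Inverse image along the universal homeomorphism $(b',b)\mapsto(b,Fb')$ gives isomorphisms
$$\tau_{X,Y}:\operatorname{ch}(XY)\to\operatorname{ch}(\psi(Y)X),\qquad \tau_{X,YY'}=\tau_{\psi(Y')X,Y}\,\tau_{XY,Y'}.\tag{a}$$

**3.2.** The category $\mathcal S$ is rigid, by 2.4(a) and 2.2(c). Let $\operatorname{Tr}\mathcal S$ be obtained by adjoining natural isomorphisms $XY\to\psi(Y)X$ subject to 3.1(a), and then adjoining summands. This is the twisted horizontal trace of [BPW], formed with graded morphism spaces. Its morphisms are given by
$$\operatorname{Hom}^\bullet_{\operatorname{Tr}}(X,Y)=\int^{P,P'\in\mathcal S}\operatorname{Hom}^\bullet(X,PP')\otimes\operatorname{Hom}^\bullet(\psi(P')P,Y),\tag{a}$$
where the integral denotes a coend. In particular, $\operatorname{Tr}$ commutes with $\boxtimes$, and $\operatorname{Tr}\mathcal S=\bigoplus_{\mathfrak o}\operatorname{Tr}\mathcal S_{\mathfrak o}$ over the $F$-stable orbits.

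**Proposition 3.3.** *The functor $\operatorname{ch}:\operatorname{Tr}\mathcal S\to\mathcal D([\mathrm{pt}/G^F])$ is $\mathcal G$-equivariant and fully faithful. For $X,Y\in\mathcal S$,*
$$\operatorname{Hom}^\bullet_{\operatorname{Tr}}(X,Y)\otimes\bar{\mathbf Q}_l=\operatorname{Hom}_{G^F}(\mathrm H^*X,\mathrm H^*Y).\tag{a}$$
*If $\zeta$ is the left adjoint of $\operatorname{ch}$ on $\mathcal D(\mathcal Y)$, then $\zeta\operatorname{ch}X\in\mathcal H$.*

Equivariance follows from the projection formula. For the rest, write $\mathcal X=[\mathrm{pt}/\tilde B]$ and $BG=[\mathrm{pt}/G]$. We have
$$\mathcal Y^2=\mathcal X^2\times_{BG^2}\mathcal X^2,$$
where, for a point $(b_1,b_2;b_3,b_4)$, the factors record $(b_2,b_3)$ and $(b_1,b_4)$. Consider two correspondences $\mathcal X^2\leftarrow\mathcal X\to BG$ over $BG^2$. The first uses the diagonal and the second the graph of $F$. Their left legs are smooth and their right legs are proper.

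Applying the first to the first factor gives a functor $\mu$ with $\mu(P\boxtimes P')=PP'$. Applying the second to the second factor gives, after a universal homeomorphism, a functor $\mu'$ with $\mu'(P\boxtimes P')=\psi(P')P$. Applying both, in the two possible orders, gives $\tau:\operatorname{ch}\mu\cong\operatorname{ch}\mu'$.

The left adjoint of the first operation has the form $f_\sharp h^*$. By smooth and proper base change it commutes with the second operation. Thus the mate of $\tau$ is an isomorphism $\zeta\operatorname{ch}\cong\mu'\mu^L$, where $\mu^L$ is left adjoint to $\mu$. Putting $\mathcal K=\mu^LX$, we get a bijection
$$\operatorname{Hom}(\mu'\mathcal K,Y)\to\operatorname{Hom}(\operatorname{ch}X,\operatorname{ch}Y),\qquad f\mapsto\operatorname{ch}(f)\circ\tau\circ\operatorname{ch}(\text{unit}).\tag{b}$$

Let $\mathcal P=\mathcal S\boxtimes\mathcal S$; by 2.3 and the Künneth formula this is the category $\mathcal S$ for $G\times G$. We show that $\mathcal K$ lies in the thick subcategory generated by $\mathcal P$. Since $X$ has a dual, $\mathcal K=(X\boxtimes1)\mu^L(1)$. Up to twist and shift, $\mu^L(1)$ is the $!$-image of $\Lambda$ under $(b,b')\mapsto(b,b';b',b)$. Over a stratum $\mathcal Y_w\times\mathcal Y_{w^{-1}}$, this map is an affine space bundle followed by a torsor under $T\times T_n$. So $\mu^L(1)$ is an iterated extension of twists and shifts of objects $\Delta\boxtimes\Delta$. This proves the claim, and also that $\zeta\operatorname{ch}X\in\mathcal H$.

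By 2.3(b) and [Bo, 4.3.2], that thick subcategory has a bounded weight structure with heart $\mathcal P$. For $P\in\mathcal P$ and $j>0$,
$$\operatorname{Hom}(\mathcal K,P[j])=\operatorname{Hom}(X,\mu P[j])=0 .$$
Hence $\mathcal K$ is an iterated extension of objects $P[-j]$ with $j\ge0$. Choose triangles $\mathcal K\to P^0\to\mathcal K'$ and $\mathcal K'\to P^1\to\mathcal K''$, with $P^i\in\mathcal P$ and $\mathcal K',\mathcal K''$ of the same kind. For any contravariant cohomological functor $h$ vanishing on $\mathcal P[j]$ for $j\ne0$, the sequence
$$h(P^1)\to h(P^0)\to h(\mathcal K)\to0$$
is exact.

Apply this to $h=\operatorname{Hom}(-,P)$ and to $h=\operatorname{Hom}(\mu'-,Y)$. Yoneda's lemma gives
$$\operatorname{Hom}(\mu'\mathcal K,Y)=\int^{P\in\mathcal P}\operatorname{Hom}(X,\mu P)\otimes\operatorname{Hom}(\mu'P,Y).$$
With (b) and 3.2(a), this is full faithfulness.

Finally, apply 2.3(a) to $\zeta\operatorname{ch}X$. It identifies the right side of (a) with $\bigoplus_{i,j}\operatorname{Hom}(\operatorname{ch}X,\operatorname{ch}Y(i)[j])\otimes\bar{\mathbf Q}_l$. Each such morphism is defined over a finite field. By Deligne's purity theorem only $j=2i$ contributes. $\square$

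**3.4.** By 3.3(a) and [DL, 7.7], the category $\operatorname{Tr}\mathcal S$ is semisimple. Its simple objects $y$, up to shift, correspond bijectively to the irreducible representations $\rho_y$ of $G^F$. More precisely,
$$\operatorname{ch}y=\rho_y\otimes M_y,$$
where $M_y$ is a Chow motive with $\operatorname{End}M_y=\Lambda$. The cohomology of $M_y$ is a line, in some degree $d(y)$. This description of the bijection does not involve $l$. On the stabilizer of $y$ we have
$$[y]=[\rho_y]+[M_y],\tag{a}$$
and $[M_y]$ is inflated from a subgroup of $\Gamma$. All of this also applies to $\mathcal S_H$ and the unipotent representations of $H^F$, equivariantly for $\Gamma$ and for pinned automorphisms commuting with $F$.

**3.5.** Two further invariants can be read from $\operatorname{Tr}\mathcal S$.

For $N$ sufficiently divisible, an object $X$ is defined over $\mathbf F_Q$, where $Q=q^N$. This gives an isomorphism $\phi_X:\psi^NX\to X$. Now $\tau_{1,X}$ is inverse image along $F$. Hence:

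(a) *The Frobenius endomorphism of $\operatorname{ch}X$ is the $N$-fold iterate of $\tau_{1,-}$ followed by $\phi_X$.*

It acts on a simple summand $y$ by a scalar $\pi(y)$, of absolute value $Q^{d(y)/2}$.

The map defining $\tau$ has degree $q^\nu$. With the normalization in 2.2, $\tau$ is therefore an isometry for Poincaré duality. So $\mathfrak D$ induces a duality on $\operatorname{Tr}\mathcal S$ which $\operatorname{ch}$ preserves. The same is true of the composite $\mathfrak D'$ of $\mathfrak D$ with $\mathcal L_\lambda\otimes-$, or with a pinned involution commuting with $F$. An isomorphism $y\to\mathfrak D'y\langle i\rangle$ equals $s(y)=\pm1$ times its transpose. The Koszul rule gives:

(b) *The resulting bilinear form on $\rho_y$ is $(-1)^{d(y)}s(y)$-symmetric.*

## 4. Unipotent representations

**4.1.** In this section $H$ is a pinned adjoint group with Frobenius map $F$, and $n=1$. Let $\mathbf c$ be an $F$-stable two-sided cell with $\mathbf a$-value $a$. Let $B_x$ denote the self-dual indecomposable Soergel bimodules, placed in perverse degree $0$.

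The category $C_{\mathbf c}$ consists of the sums of $B_x$ with $x\in\mathbf c$. Its product $X\star Y$ is the part in $C_{\mathbf c}$ of the $a$-th perverse cohomology of $XY$. Transport of bimodules along the ring automorphism $F^*$ is a monoidal automorphism $\psi$ of $C_{\mathbf c}$. All of this is defined over $\mathbf Q$. Rescaling degree $j$ by $q^{j/2}$ identifies $\psi$ with the diagram automorphism over $\mathbf Q(\sqrt q)$.

The *$\psi$-centre* $\mathcal Z^{\mathbf c}$ consists of the objects $z\in C_{\mathbf c}$ with isomorphisms $\psi(L)\star z\to z\star L$, natural and multiplicative in $L$. We use two results of [L4] on the irreducible unipotent $\bar{\mathbf Q}_l$-representations $\rho$ belonging to $\mathbf c$.

(a) The multiplicity of $\rho$ in $\mathrm H^j(B_x)$ is invariant under $j\mapsto-j$. It is $0$ unless $\mathbf c\preceq x$ and $|j|\le a$. (See [L4, 1.3].)

(b) The truncated restriction $\underline\zeta\rho$, a quotient of ${}^pH^a(\zeta\rho)$, carries a half-braiding and defines an equivalence with the centre. The multiplicity of $B_x$ in $\underline\zeta\rho$ is that of $\rho$ in $\mathrm H^a(B_x)$, for $x\in\mathbf c$. (See [L4, 2.9, 6.3, 6.6].)

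**Proposition 4.2.** *The functor $\underline\zeta$ lifts to a $\Lambda$-linear functor on the motives $\operatorname{ch}(y)[d(y)]$ with $\rho_y$ in $\mathbf c$. The lift commutes with $\Gamma$ and with pinned isomorphisms respecting $F$. Thus the simple object $z\in\mathcal Z^{\mathbf c}$ attached to $\rho_y$ satisfies $[z]=[y]$.*

Pass to the orbit categories for the Tate twist, whose morphism spaces are $\bigoplus_i\operatorname{Hom}(X,Y(i))$. By 2.3 and 3.3, these are $\Lambda$-structures on the $l$-adic morphism spaces. By 2.4(a), $C_{\mathbf c}$ is now a full subcategory of $\mathcal H$. Set $M=\operatorname{ch}(y)[d(y)]$ and $\rho=rM$.

Since $C_{\mathbf c}$ is semisimple, there is a universal morphism $u:\zeta M\to z[-a]$ with $z\in C_{\mathbf c}$. Adjunction and 4.1(a) give $\operatorname{Hom}(\zeta M,B_x[j])=0$ for $j<-a$. So $\zeta\rho$ lies in perverse degrees $\le a$. The quotient map therefore induces injections
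$$\operatorname{Hom}(\underline\zeta\rho,B_x)\to\operatorname{Hom}(\zeta\rho,B_x[-a])\qquad(x\in\mathbf c).$$
They are bijective by 4.1(a),(b). Hence the quotient map is the realization of $u$.

Let $L\in C_{\mathbf c}$, with dual $L^*$. Then
$$\operatorname{Hom}(\zeta M\cdot L,B_x[j])=\operatorname{Hom}(M,\operatorname{ch}(B_xL^*)[j]).$$
The summands $B_{x'}[i]$ of $B_xL^*$ have either $x'\prec\mathbf c$, or $x'\in\mathbf c$ and $|i|\le a$. So this group vanishes for $j<-2a$. It also vanishes for $x\prec\mathbf c$. Thus $u$ induces a canonical morphism $\zeta M\cdot L\to z\star L[-2a]$, and likewise $\psi L\cdot\zeta M\to\psi L\star z[-2a]$.

The isomorphism $\psi L\cdot\zeta M\cong\zeta M\cdot L$ of [L4, 2.6] is defined by base change, so it exists for motives. The half-braiding of [L4, 2.9] is the map it induces on the two quotients of ${}^pH^{2a}$ just described. It is therefore the unique morphism $\psi L\star z\to z\star L$ making the resulting square commute. As the unique solution of a linear equation over $\Lambda$, it is defined over $\Lambda$. Equivariance follows from these universal descriptions. $\square$

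For a simple object $z$, define its *parity* by $\operatorname{par}z=|x|+a\bmod2$, where $B_x$ is any summand of $z$. By 4.1(b) this equals $d(y)\bmod2$.

**4.3.** We recall the facts about unipotent characters which are needed.

(a) The Frobenius eigenvalues on Deligne–Lusztig varieties are roots of unity times half-integral powers of $q$ ([DM], [L1, Ch. 11]). Hence $\pi(y)/Q^{d(y)/2}$ is a root of unity.

For the next two facts, suppose that $F$ permutes the simple factors of $H$ transitively. See [G1], [GM, 4.5], [L3].

(b) A real-valued unipotent character is rational-valued or lies in the principal series. Non-real ones occur only in types $G_2,F_4,E_6,E_7,E_8$, and pinned automorphisms commuting with $F$ fix them.

(c) A non-real cuspidal unipotent character has multiplicity $\pm1$ in some $R_w^1$. The other non-real ones occur in types $E_7,E_8$. They lie in the Harish-Chandra series of a non-real cuspidal character, with relative Weyl group $A_1$ or $G_2$. So they have multiplicity $\pm1$ or $\pm2$ in some $R^1_w$.

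**Proposition 4.4.** *Let a finite group $E$ act through $\Gamma$ and through pinned automorphisms of $H$ commuting with $F$. Let $\rho$ be an $E$-stable irreducible unipotent representation, and $z$ the corresponding object of the $\psi$-centre. Then*
$$[\rho]=[z]+\operatorname{par}(z)[\mathbb H_p].$$

Write $\rho=\rho_y$, and let $K\subset\Lambda$ be the fixed field of $E$. By 3.4(a) and 4.2, it suffices to prove $[M_y]=d(y)[\mathbb H_p]$ in $\operatorname{Br}K$. At finite places this follows from 1.2 and 4.3(a).

Consider a real place, with complex conjugation $c$, and choose $g\in E$ above $c$. Write $H=\prod H_i$ according to the $F$-orbits of simple factors. Then $\rho=\boxtimes\rho_i$ and $M_y=\bigotimes M_i$. The real invariant and the degree are both additive, so we may treat the following three cases separately.

- If $\rho_i$ is rational-valued, then $[M_i]\in\operatorname{Br}\mathbf Q$. The required identity holds at all finite places, hence at infinity by reciprocity.
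- If $\rho_i$ is in the principal series, it occurs in $\operatorname{ch}(1)$, the motive of a finite set. So $M_i$ is a Tate motive.
- If $\rho_i$ is not real, then 4.3(b) shows that the cycle of $g$ through $i$ has even length. Up to twists, the motives along this cycle alternate between $M_i$ and $cM_i$. The product $M_i\otimes cM_i$ has even degree, and interchanging its factors shows that its real invariant is trivial. $\square$

## 5. Jordan decomposition

**5.1.** Fix $\mathfrak o$ and $H$ as in 2.5. By 3.2(a), the invertible objects of $\mathcal N_{\mathfrak o}$ which survive in the trace become isomorphic up to shift. The graded endomorphism ring of one of them is $R'_\chi/(f-\psi'f)$, where $\psi'$ acts on linear forms by $q$ times an automorphism of finite order. This ring is $\Lambda$. So $\operatorname{Tr}\mathcal N_{\mathfrak o}$ has one simple object $e$ up to shift.

By 2.5(a), the simple objects of $\operatorname{Tr}\mathcal S_{\mathfrak o}$ are the $y\boxtimes e$, with $y$ simple in $\operatorname{Tr}\mathcal S_H$. This gives a $\mathcal G$-equivariant bijection
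$$\rho=\rho_{y\boxtimes e}\ \longleftrightarrow\ \rho_u=\rho_y$$
between the Lusztig series of $\mathfrak o$ and the unipotent characters of $H^F$.

Let $y_0$ be the Steinberg summand of $1\in\operatorname{Tr}\mathcal S_H$. Then $M_{y_0}=\Lambda$. Also $[y_0]=[\mathrm{St}]=0$, by 1.1(a) applied to the line of Borel invariants. Set $\rho_{\mathfrak o}=\rho_{y_0\boxtimes e}$. We show:
$$\pi(y\boxtimes e)=\pi(y)\,\pi(y_0\boxtimes e),\qquad d(y\boxtimes e)=d(y)+d(y_0\boxtimes e).\tag{a}$$

The isomorphisms $\phi$ of 3.5 are monoidal and act on $1\langle-1\rangle$ by $Q$. For $N$ sufficiently divisible, they commute with any given finite set of morphisms. As in 2.4, these properties determine $\phi$ on the generators of $\mathcal S_H$. So $G$ and $H$ define the same $\phi$ on $\mathcal S_H$. The first identity now follows from 3.5(a). The second follows by taking absolute values.

On Grothendieck groups modulo shift, $i_\chi$ takes $\Delta_w$ to $\Delta_{w,\chi}$ [LY]. By (a), our bijection therefore preserves multiplicities in Deligne–Lusztig characters, up to one common sign. The series contains a unique constituent of the Gelfand–Graev representation. It occurs there once, and has multiplicity $(-1)^{|w|}$ in each $R_w^\theta$ of the series [DL, 10.7]. Among unipotent characters, these multiplicities characterize $\mathrm{St}$. Hence this constituent is $\rho_{\mathfrak o}$.

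**Theorem 5.2.** *Let $E\subset\mathcal G$ be the stabilizer of $\rho$, acting on $H$ as in 2.5. Then*
$$[\rho]=[\rho_u]+[\rho_{\mathfrak o}]\quad\text{in }H^2(E,\Lambda^*).$$

Let $K$ be the fixed field of $E$. Apply 3.4(a) to $y\boxtimes e$, $y$ and $y_0\boxtimes e$. Since $[y\boxtimes e]=[y]+[e]$ and $[y_0]=0$, the class $[\rho_u]+[\rho_{\mathfrak o}]-[\rho]$ is the inflation of
$$\delta=[M_{y\boxtimes e}]-[M_y]-[M_{y_0\boxtimes e}]\in\operatorname{Br}K.$$
By 1.2 and 5.1(a), $\delta$ vanishes at every finite place.

At a real place, lift complex conjugation to $g=(\lambda,c)\in E$. This is an involution, because $c(\lambda)=\lambda^{-1}$. The duality $\mathcal L_\lambda\otimes\mathfrak D$ acts on $\Xi$ as $g$ does. By 2.5(a) it is a product. Its first factor is Verdier duality for $H$, composed with the pinned involution defined by $g$. Thus $s(y\boxtimes e)=s(y)s(e)$, and $s(y_0)=\operatorname{sgn}_g[\mathrm{St}]=1$. Now 3.5(b), 1.1(b) and 5.1(a) give
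$$\operatorname{sgn}_g[\rho]=\operatorname{sgn}_g[\rho_u]\,\operatorname{sgn}_g[\rho_{\mathfrak o}].$$
So $\delta$ vanishes at this place too. The Hasse principle gives $\delta=0$. $\square$

## 6. Equivalence with the $\psi$-centre over $\mathbf Q$

**6.1.** Let $\mathcal Z$ be the sum of the categories $\mathcal Z^{\mathbf c}$ over all $F$-stable orbits $\mathfrak o$ and all $F$-stable cells $\mathbf c$ of $H_{\mathfrak o}$. The group $\mathcal G$ acts on it by conjugating scalars and transporting bimodules along $\Phi_{\mathfrak o}\to\Phi_{g\mathfrak o}$.

Let $\mathcal Z_{\mathbf Q}=\mathcal Z^0_{\mathbf Q}\oplus\mathcal Z^1_{\mathbf Q}$ be the category of $\Gamma$-equivariant objects, decomposed by parity. It is the $\psi$-centre of a $\mathbf Q$-linear monoidal category built from the root datum alone. For $\mathfrak o=\{1\}$, that category is the sum of the $C_{\mathbf c}$ over $\mathbf Q$. Write $\mathbb H_p\otimes\mathcal Z^1_{\mathbf Q}$ for the category of $\mathbb H_p$-modules in $\mathcal Z^1_{\mathbf Q}$.

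Suppose that $g=(\lambda,\sigma)\in\mathcal G$ acts on $p$-th roots of $1$ by the exponent $a_g\in\mathbf F_p^*$. Since the centre is connected, we can choose $t_g\in T^F$ on which every simple root takes the value $a_g$. Let $\omega$ be the central character of $\rho_{\mathfrak o}$. For $g,g'$ fixing $\mathfrak o$, set
$$\kappa_{\mathfrak o}(g,g')=\lambda(t_{g'})\,\omega(t_{gg'}t_g^{-1}t_{g'}^{-1}).$$

**Lemma 6.2.** *The cocycle $\kappa_{\mathfrak o}$ represents $[\rho_{\mathfrak o}]$. Its class is killed by $2$, and is $0$ if $G$ is adjoint.*

An isomorphism $g\rho_{\mathfrak o}\to\rho_{\mathfrak o}$ is a $\sigma$-semilinear map $f_g$ with $hf_g=\lambda(h)f_gh$ for $h\in G^F$. The map $t_gf_g$ preserves the Whittaker line. Normalize it to fix a chosen vector $v$ of that line. Then
$$f_gf_{g'}v=\lambda(t_{g'})\,t_{g'}^{-1}t_g^{-1}v=\kappa_{\mathfrak o}(g,g')f_{gg'}v .$$

Let $\eta$ be the sum of the positive coroots. We have $t_g^2=\eta(a_g)z_g$ with $z_g$ central, and $\lambda(\eta(a_{g'}))=1$. Since $\omega=\lambda\,\sigma(\omega)$ on the centre, $\kappa_{\mathfrak o}^2$ is the coboundary of $g\mapsto\omega(z_g)^{-1}$. If $G$ is adjoint, then $\lambda=1$ and $g\mapsto t_g$ is a homomorphism. $\square$

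**Theorem 6.3.** *Let $G$ have connected centre.*

(a) *There is a $\mathcal G$-equivariant bijection $\rho\mapsto z_\rho$ from the irreducible representations of $G^F$ to the simple objects of $\mathcal Z$. It is independent of $l$, and extends the bijection of [L4, 6.3]. For $\rho$ in the series of $\mathfrak o$, we have on the stabilizer of $\rho$*
$$[\rho]=[z_\rho]+\operatorname{par}(z_\rho)[\mathbb H_p]+[\kappa_{\mathfrak o}].$$

(b) *If $G$ is adjoint, this bijection is induced by a $\mathbf Q$-linear equivalence, unique up to isomorphism,*
$$\operatorname{Rep}_{\mathbf Q}(G^F)\simeq\mathcal Z^0_{\mathbf Q}\oplus(\mathbb H_p\otimes\mathcal Z^1_{\mathbf Q}).$$

Compose the bijections of 5.1 and 4.2. The formula in (a) follows from 5.2, 4.4 and 6.2.

In (b), both sides are semisimple. Such a category is determined by its $\Gamma$-set of simple objects over $\Lambda$ together with their Brauer classes. These agree by (a), since $[\kappa_{\mathfrak o}]=0$. Uniqueness follows from the Skolem–Noether theorem. $\square$

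**6.4.** The twist in 6.3(b) cannot be omitted. Let $G^F=PGU_3(q)$, and let $\mathbf c$ be the middle cell. Its only unipotent representation is the cuspidal one. For a simple reflection $s$, this occurs exactly once in $\mathrm H^*(L_{s,1})$, in degree $1$. So $[z]=0$ by 4.2 and 1.1(a), and $z$ is odd. The $\psi$-centre over $\mathbf Q$ is thus the category of vector spaces, while $\operatorname{Rep}^{\mathbf c}_{\mathbf Q}(G^F)$ is that of $\mathbb H_p$-modules. This agrees with [O1]. The untwisted statement is therefore false over $\mathbf Q$, $\mathbf R$ and $\mathbf Q_p$.

## 7. Schur indices

**7.1.** Let $G_1$ be any connected reductive group over $\mathbf F_q$. Choose a regular embedding $G_1\subset G$, so that $G$ has connected centre and the same derived group. An irreducible representation $\rho_1$ of $G_1^F$ occurs in some irreducible representation $\rho$ of $G^F$, with multiplicity one [L2].

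Let $\Gamma_1\subset\Gamma$ be the stabilizer of $\rho_1$. Let $A_1\subset A$ be the character group of $G^F/G_1^F$, and $E$ the stabilizer of $\rho$ in $A_1\rtimes\Gamma_1$. By Clifford theory $E\to\Gamma_1$ is onto; let $E_0$ be its kernel.

(a) *Inflation $H^2(\Gamma_1,\Lambda^*)\to H^2(E,\Lambda^*)$ is injective and takes $[\rho_1]$ to $[\rho]$.*

The semilinear maps defining $[\rho]$ commute with $G_1^F$, so they preserve the subspace $\rho_1$. This gives the second assertion. Any character of $E_0\subset A_1$ is evaluation at some $h\in G^F$. It extends to the $1$-cocycle $(\lambda,\sigma)\mapsto\lambda(h)$ of $E$. So the transgression vanishes, and inflation is injective.

Thus Theorem 6.3 determines the Brauer classes for every connected reductive group.

**Theorem 7.2.** *Let $G_1$ be a connected reductive group over $\mathbf F_q$. Every irreducible character of $G_1^F$ has Schur index $1$ or $2$ over $\mathbf Q$.*

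By 7.1(a), 5.2 and 6.2, it suffices to show that $2[\rho_u]=0$ on $E$. Write $H=\prod H_i$ and $\rho_u=\boxtimes\rho_i$ as in 4.4. Let $\rho'$ be the product of the real-valued $\rho_i$. It is $E$-stable, and the invariants in $\rho'\otimes\rho'$ form a line. By 1.1(a), $2[\rho']=0$.

Now let $\rho_i=\rho_{y_i}$ be non-real, so that $H_i$ has exceptional type. The group $E$ acts on $\Phi_{\mathfrak o}$ through elements of $W$. These preserve each irreducible component of $\Phi$, and each such component contains at most one exceptional component of $\Phi_\chi$. Hence $E$ preserves every simple factor of $H_i$. The subgroup $E'$ acting trivially on $H_i$ has index at most $2$, and equals $E$ unless the type is $E_6$.

Let $X$ be a product of generators of $\mathcal S_{H_i}$. It is defined over $\mathbf Q$, hence $E'$-equivariant. By 1.1(a), the dimension of $\operatorname{Hom}^\bullet(X,y_i)$ kills $[y_i]$ on $E'$. Up to sign, this dimension is the multiplicity of $\rho_i$ in the Euler characteristic of $\mathrm H^*(X)$. These Euler characteristics span the $R_w^1$ over $\mathbf Z$. So every integer $\langle\rho_i,R_w^1\rangle$ kills $[y_i]$ on $E'$.

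By 4.3(c), this restricted class is killed by $2$, and is $0$ in type $E_6$. Using corestriction in type $E_6$, we get $2[y_i]=0$ on $E$ in all cases. By 4.2 and 4.4, $2[\rho_i]=0$. Adding these classes to $[\rho']$ gives $2[\rho_u]=0$. $\square$

## References

[BN] D. Ben-Zvi and D. Nadler, *The character theory of a complex group*, arXiv:0904.1247.

[BPW] A. Beliakova, K. Putyra and S. Wehrli, *Quantum link homology via trace functor I*, Invent. Math. 215 (2019).

[Bo] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

[CD1] D.-C. Cisinski and F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[CD2] D.-C. Cisinski and F. Déglise, *Étale motives*, Compos. Math. 152 (2016).

[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. Math. 103 (1976).

[DM] F. Digne and J. Michel, *Fonctions L des variétés de Deligne–Lusztig et descente de Shintani*, Mém. Soc. Math. France 20 (1985).

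[E1] A. Eteve, *Jordan decomposition, categorical traces and Deligne–Lusztig theory*, arXiv:2501.04113.

[E2] A. Eteve, *Generic unipotent representations of finite reductive groups*, arXiv:2611.16014.

[GRV] D. Gaitsgory, N. Rozenblyum and Y. Varshavsky, *Applications of (higher) categorical trace II: Deligne–Lusztig theory*, arXiv:2603.26957.

[G1] M. Geck, *Character values, Schur indices and character sheaves*, Represent. Theory 7 (2003).

[G2] M. Geck, *The Schur indices of the cuspidal unipotent characters of the finite Chevalley groups $E_7(q)$*, Osaka J. Math. 42 (2005).

[GM] M. Geck and G. Malle, *The character theory of finite groups of Lie type*, Cambridge Univ. Press, 2020.

[H] D. Hébert, *Structure de poids à la Bondarko sur les motifs de Beilinson*, Compos. Math. 147 (2011).

[Kh] A. Khan, *Virtual fundamental classes of derived stacks I*, arXiv:1909.01332.

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. Math. Studies 107, 1984.

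[L2] G. Lusztig, *On the representations of reductive groups with disconnected centre*, Astérisque 168 (1988).

[L3] G. Lusztig, *Rationality properties of unipotent representations*, J. Algebra 258 (2002).

[L4] G. Lusztig, *Unipotent representations as a categorical centre*, arXiv:1401.2889.

[L5] G. Lusztig, *Non-unipotent representations and categorical centres*, arXiv:1611.08296.

[LY] G. Lusztig and Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020).

[M] J. S. Milne, *Motives over finite fields*, Proc. Sympos. Pure Math. 55 (1994).

[O1] Z. Ohmori, *The Schur indices of the cuspidal unipotent characters of the finite unitary groups*, Proc. Japan Acad. Ser. A 72 (1996).

[O2] J. Ohmori, *Rationality of certain cuspidal unipotent representations in crystalline cohomology groups*, Hokkaido Math. J. 40 (2011).

[R] W. Reeves, *Unipotent representations and the categorical trace of Frobenius*, arXiv:2609.39721.

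[RS] T. Richarz and J. Scholbach, *The intersection motive of the moduli stack of shtukas*, Forum Math. Sigma 8 (2020).

[SV] B. Srinivasan and C. R. Vinroot, *Galois group action and Jordan decomposition of characters of finite reductive groups with connected center*, J. Algebra 558 (2020).

[SW] W. Soergel and M. Wendt, *Perverse motives and graded derived category $\mathcal O$*, J. Inst. Math. Jussieu 17 (2018).

[T] A. Turull, *The Schur indices of the irreducible characters of the special linear groups*, J. Algebra 235 (2001).
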